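\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\ve}{\mathbf v}
\newcommand{\we}{\mathbf w}
\newcommand{\hw}{\hat{\mathbf w}}
\newcommand{\no}{\mathbf n}
\newcommand{\ba}{\mathbf a}
\newcommand{\U}{\mathbf U}
\newcommand{\Y}{\mathbf Y}
\newcommand{\A}{\mathcal A}
\newcommand{\K}{\mathcal K}
\newcommand{\RR}{\mathcal R}
\newcommand{\p}{\partial}
\newcommand{\pt}{\partial_t^\circ}
\newcommand{\G}{\Gamma}
\newcommand{\jr}{\langle\rho\rangle}
\newcommand{\jump}[1]{\llbracket #1\rrbracket}

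\begin{document}
\title{Vortex Sheets with Surface Tension as Sharp Interface Limit\\ of a Navier-Stokes/Allen-Cahn System}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a Navier-Stokes/Allen-Cahn system on the two- and three-dimensional torus when the interface thickness $\eps$, the mobility $m_\eps=m\eps$ and the viscosity $\nu_\eps=O(\eps^2)$ vanish together. For well-prepared data and on a time interval independent of $\eps$, the solutions are shown to converge to the two-phase Euler equations with surface tension. The tangential velocity of the limit jumps across the interface. The jump may have any size, provided that $m$ is large enough in comparison. No analyticity, monotonicity or symmetry is assumed. Inside the interface the velocity solves a system of Prandtl type with a friction law in normal direction, which we solve in Sobolev spaces. The main step is a uniform estimate for the linearized equations. It shows that the diffuse interface suppresses the fast Kelvin-Helmholtz instability of the shear layer inside it.
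\end{abstract}

\section{Introduction and Main Result}

The boundary between two immiscible fluids can be modelled by a hypersurface or by a layer of small thickness $\eps$. Sharp interface limits connect the two descriptions. For viscous fluids the limit velocity is continuous across the interface, and the available convergence proofs rely on the viscous dissipation. At high Reynolds numbers one expects another limit: two ideal fluids that slide along each other, separated by a vortex sheet with surface tension. A diffuse interface that approximates such a flow carries a shear of size $1/\eps$. In this paper we show that such an interface can be stable uniformly in $\eps$, and we justify the limit.

On the torus $\T^d$, $d\in\{2,3\}$, we consider the Navier-Stokes/Allen-Cahn system
\begin{align}
\p_t\ve_\eps+\ve_\eps\cdot\nabla\ve_\eps-\nu_\eps\Delta\ve_\eps+\nabla p_\eps&=-\eps\Div(\nabla c_\eps\otimes\nabla c_\eps),\qquad \Div\ve_\eps=0,\label{NS}\\
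\p_tc_\eps+\ve_\eps\cdot\nabla c_\eps&=m_\eps\big(\Delta c_\eps-\eps^{-2}f'(c_\eps)\big)\label{AC}
\end{align}
for the velocity $\ve_\eps$, the pressure $p_\eps$ and the order parameter $c_\eps$. With constants $m>0$ and $K\ge2$, the mobility and the viscosity satisfy
\begin{equation}\label{scaling}
m_\eps=m\eps,\qquad \eps^K\le\nu_\eps\le K\eps^2 .
\end{equation}
The potential $f$ is smooth and even, $f(\pm1)=f'(\pm1)=0$, $\alpha^2:=f''(\pm1)>0$ with $\alpha>0$, and $f>0$ on $(-1,1)$. The optimal profile $\theta_0$ is the odd increasing solution of $\theta_0''=f'(\theta_0)$ with limits $\pm1$. Its derivative is comparable to $e^{-\alpha|\rho|}$. We put $\sigma=\int_\R(\theta_0')^2\,d\rho$.

The limit is the two-phase Euler system with surface tension:
\begin{alignat}{2}
\p_t\ve_0^\pm+\ve_0^\pm\cdot\nabla\ve_0^\pm+\nabla p_0^\pm=0,\qquad\Div\ve_0^\pm&=0&\qquad&\text{in }\Omega_t^\pm,\label{E1}\\
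\ve_0^\pm\cdot\no=V_\G,\qquad \jump{p_0}&=\sigma H_\G&&\text{on }\G_t.\label{E2}
\end{alignat}
Here $\G_t$ is a closed hypersurface that divides $\T^d$ into two connected open sets $\Omega_t^\pm$, and $\G$, $\Omega^\pm$ are the corresponding sets in space-time. The signed distance $d_\G$ is positive in $\Omega^+$. On $\G$ we have $\no=\nabla d_\G$, $V_\G=-\p_td_\G$, $H_\G=-\Delta d_\G$ and $\jump{p_0}=p_0^+-p_0^-$. Local well-posedness of this problem is known in various geometric settings, see Ambrose \cite{Am}, Ambrose and Masmoudi \cite{AmM}, Cheng, Coutand and Shkoller \cite{CCS}, and Shatah and Zeng \cite{SZ}. We assume that a smooth solution is given.

Let us recall what is known for fixed viscosity. A constant mobility leads to a two-phase flow coupled to mean curvature flow, see Abels and Liu \cite{AL}, Abels and Fei \cite{AF}, and Hensel and Liu \cite{HL}. Abels, Fei and Moser \cite{AFeM} obtained the classical two-phase Navier-Stokes system for $m_\eps=\sqrt\eps$, in two dimensions and for short times. Abels, Fischer and Moser \cite{AFiM} covered $m_\eps=m\eps^\beta$, $0<\beta<2$, for equal viscosities by a relative entropy method. Recent works treat higher order convergence in three dimensions \cite{AFLM}, a mass-conserving variant \cite{AMu} and Brakke flows \cite{LT}. We are not aware of a result for \eqref{NS}-\eqref{AC} in which the viscosity vanishes or the limit velocity is discontinuous.

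Two obstacles appear in that case. First, in a homogeneous fluid a shear layer of thickness $\eps$ typically has unstable modes with growth rate of order $1/\eps$. A viscosity as in \eqref{scaling} is too weak to damp them. Accordingly, the approximations of vortex sheets by thin layers due to Benedetto and Pulvirenti \cite{BP} and Caflisch, Lombardo and Sammartino \cite{CLS} use analytic data. Second, a thin viscous layer is described by Prandtl's equation, whose linearization can be ill-posed in Sobolev spaces, see G\'erard-Varet and Dormy \cite{GD}.

In our setting Prandtl's equation is replaced by the following \emph{layer system}. Its unknowns $\U,W,P$ depend on a stretched variable $\rho\in\R$ and on $(s,t)\in\G$, and $\nu=\nu_\eps/\eps^2\in[0,K]$:
\begin{equation}\label{layer}
\begin{gathered}
\mathbf P_\G(\p_t+\U\cdot\nabla)\U+W\p_\rho\U+\nabla_\G P=\nu\p_\rho^2\U,\qquad \U\cdot\no=V_\G,\\
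\Div_\G\U+\p_\rho W=0,\qquad m\,\p_\rho P=-(\theta_0')^2W,\qquad \lim_{\rho\to\pm\infty}(\U,P)=(\ve_0^\pm,p_0^\pm)|_\G .
\end{gathered}
\end{equation}
Here $\mathbf P_\G$ is the tangential projection, and $\p_t+\U\cdot\nabla$ is a derivative along $\G$. Instead of Prandtl's relation $\p_\rho P=0$ we have a Darcy law for the flux $W$ through the level sets of the order parameter.

Let $\RR$ be the set of smooth functions on $\R\times\G$ (or $\R\times\G_0$) all of whose derivatives are $O(e^{-\gamma|\rho|})$ for some $\gamma>0$. We call $\U$ a \emph{confined profile} if $\U\cdot\no=V_\G$, $\U\to\ve_0^\pm|_\G$ as $\rho\to\pm\infty$, and $\p_\rho\U/\theta_0'\in\RR$. Its shear is measured by
\[
S(\U):=\sup\,(1+\rho^2)\frac{|\p_\rho\U|}{\theta_0'(\rho)} .
\]
We fix smooth functions $\Theta^\pm(\rho)$ with $\Theta^++\Theta^-=1$ and $\Theta^\pm=1$ for $\pm\rho\ge1$. Then $\sum_\pm\Theta^\pm\ve_0^\pm|_\G$ is confined, and its shear is a fixed multiple of $\sup|\jump{\ve_0}|$.

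Our main result is the following.

\begin{thm}\label{main}
Let $d\in\{2,3\}$ and let $(\ve_0^\pm,p_0^\pm,\G)$ be a smooth solution of \eqref{E1}-\eqref{E2} on $[0,T_0]$. There is $m_*>0$, depending only on $f$ and $\G$, with the following property. Let $\U^0$ be a confined profile on $\G_0$ and let \eqref{scaling} hold with $m>m_*S(\U^0)$. Then there are $T\in(0,T_0]$, $L\in\mathbb N$ and, for small $\eps$, smooth functions $\ve_A,c_A$ on $\T^d\times[0,T]$ with $\Div\ve_A=0$ such that the following holds.

\emph{1.} The layer system \eqref{layer} has a confined solution $\U$ on $[0,T]$ with initial value $\U^0$, and
\begin{equation}\label{form}
c_A=\theta_0(\rho)+O(\eps),\qquad \ve_A=\ve_0^\pm+\zeta\big(\U(\rho,s,t)-\ve_0^\pm(s,t)\big)+O(\eps)\qquad\text{uniformly in }\Omega^\pm .
\end{equation}
Here $s$ is the nearest point of $\G_t$ and $\zeta$ is a cutoff function equal to $1$ near $\G$. Near $\G$ we have $\eps\rho=d_\G+O(\eps)$, and in the rest of $\Omega^\pm$ the function $\pm\eps\rho$ has a positive lower bound.

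\emph{2.} Let $N\ge3L$ and let $\eps$ be sufficiently small. For all initial data with $\Div\ve_{0,\eps}=0$ and
\[
\|\ve_{0,\eps}-\ve_A(0)\|_{H^1}+\|c_{0,\eps}-c_A(0)\|_{H^2}\le\eps^N,
\]
the strong solution of \eqref{NS}-\eqref{AC} exists on $[0,T]$ and satisfies
\begin{equation}\label{err}
\sup_{t\in[0,T]}\big(\|\ve_\eps-\ve_A\|_{H^1}+\|c_\eps-c_A\|_{H^2}\big)\le\eps^{N-L}.
\end{equation}
In particular, $c_\eps\to\pm1$ locally uniformly in $\Omega^\pm$, and
\begin{equation}\label{conv}
\sup_{t\in[0,T]}\big(\|\ve_\eps-\ve_0^\pm\|_{L^2(\Omega_t^\pm)}+\|c_\eps\mp1\|_{L^2(\Omega_t^\pm)}\big)\le C\sqrt\eps .
\end{equation}
\end{thm}

\begin{rem}
(a) The outer flows may be rotational, and $\U^0$ need not be monotone. By \eqref{form}, the rate in \eqref{conv} is optimal.

(b) If the initial velocity is continuous, we can take $\U^0$ independent of $\rho$, and every $m>0$ is allowed. A vortex sheet still forms. For fluids starting from rest, \eqref{E1}-\eqref{E2} give $\p_t\jump{\ve_0}=-\sigma\nabla_\G H_\G$ at $t=0$.

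(c) The time $T$ is restricted only by the requirement that $\U$ exists and stays confined with $m_*S(\U)<m$, uniformly for the values of $\nu$ that occur. We do not prove convergence on the whole life span of the vortex sheet, nor for small $m$ or for data that are not well-prepared.
\end{rem}

As in de Mottoni and Schatzman \cite{dMS}, Alikakos, Bates and Chen \cite{ABC} and \cite{AFeM}, we construct an approximate solution and prove that it is stable. We also borrow the $\eps$-dependent coordinates of \cite{AFeM}, and a spectral decomposition that goes back to \cite{dMS} and Chen \cite{Ch}.

The new ingredients are the system \eqref{layer} and the stability estimate. In \eqref{layer} the Darcy law yields the dissipation $\int(\theta_0')^2W^2$. This recovers the tangential derivative lost in $W\p_\rho\U$ as long as $|\p_\rho\U|\le C\theta_0'$. In the linearized system for $(\we,u)$, we remove the term of size $1/\eps$ by passing to $\we-u\,\p_\rho\U/\theta_0'$. This is a good unknown in the sense of Alinhac \cite{Ali}. A closely related cancellation, with the magnetic flux function in the role of the order parameter, was used for MHD boundary layers by Liu, Xie and Yang \cite{LXY} and by G\'erard-Varet and Prestipino \cite{GP}. Here the layer is free and curved, and the good unknown is not divergence free. Its gradient part $\nabla\pi$ has two effects. It cancels the shear in the equation for $u$. It also adds the term $-\|\nabla\pi\|_{L^2}^2$ to the energy. This term is what remains of the Kelvin-Helmholtz instability, and the surface energy dominates it.

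Section~\ref{S2} collects coordinates, classes of remainder terms, a potential estimate and the spectral estimate. In Section~\ref{S3} we solve the layer system and construct the approximate solution. Its stability is shown in Section~\ref{S4}, and Theorem~\ref{main} is proved in Section~\ref{S5}. The appendix treats the linearization of \eqref{E1}-\eqref{E2}.

\section{Preliminaries}\label{S2}

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the product in $L^2$, $\mathbb P$ for the Helmholtz projection, and $\jr=(1+\rho^2)^{1/2}$. Constants $C$ are independent of $\eps$, $t$ and $\nu\in[0,K]$. Constants $C_*,c_*>0$ depend only on $f$ and $\G$. Throughout, $\eps$ is small in dependence on all other data.

\subsection{Coordinates}\label{coord}

Let $\G^\eps$ be the normal graph over $\G$ of a function that is $O(\eps)$ in every $C^k$. Let $r$ be the signed distance to $\G_t^\eps$ and $s$ the nearest point. We fix $\delta>0$ so small that $(r,s)$ are smooth coordinates on $\{|r|\le4\delta\}$. The constants $C_*,c_*$ will not depend on $\delta$. In these coordinates we put
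\[
\no=\nabla r,\qquad V=-\p_tr,\qquad \p_\no=\no\cdot\nabla,\qquad \nabla_\tau=\nabla-\no\p_\no .
\]
The functions $\no$ and $V$ do not depend on $r$. The operators $\nabla_\G,\Div_\G,\Delta_\G$ now refer to $\G^\eps_t$. We have $\nabla_\tau=(I+O(r))\nabla_\G$ and $dx=(1+O(r))\,dr\,ds$.

Let $\zeta=\zeta(r)\in[0,1]$ be a smooth cutoff with $\zeta=1$ for $|r|\le2\delta$ and $\zeta=0$ for $|r|\ge3\delta$. A function $\eta$ on $\G_t^\eps$ is identified with the function $\zeta(r)\eta(s)$ on $\T^d$. Its Sobolev norms are always taken on $\G_t^\eps$.

\subsection{The Stretched Variable and Remainder Terms}

Let $\vartheta$ be smooth and odd with $0\le\vartheta'\le1$, $\vartheta(r)=r$ for $|r|\le\delta$ and $\vartheta'(r)=0$ for $|r|\ge2\delta$. On all of $\T^d$ we set
\[
\rho=\vartheta(r)/\eps,\qquad g_0=\theta_0'(\rho)/\eps .
\]
Let $\A$ be the class of families $F=\hat F_\eps(\rho,x,t)$ for which, uniformly in $\eps$, all derivatives of $\hat F_\eps$ are bounded and all derivatives of $\p_\rho\hat F_\eps$ decay faster than any power of $|\rho|$. Let $\A_0$ be the subclass for which $\hat F_\eps$ itself has this decay. Then $\A$ is an algebra and $\A_0$ is an ideal. Both are invariant under $\eps\nabla$ and $\nabla_\tau$, and $r\A_0\subset\eps\A_0$.

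An expression with a factor from $\A_0$ is $O(\eps^\infty)$ for $|r|\ge\delta$. We do not display such contributions, since the stated error bounds absorb them. For $F\in\A_0$ and $\varphi$ supported in $\{|r|\le3\delta\}$, rescaling gives
\begin{equation}\label{resc}
\|F\varphi\|\le C\sqrt\eps\,\sup_r\|\varphi(r,\cdot)\|,\qquad \int\|(F\varphi)(r,\cdot)\|\,dr\le C\sqrt\eps\,\|\varphi\| .
\end{equation}
Moreover, for $F\in\A_0$ and $\eta\in H^1(\G^\eps_t)$,
\begin{equation}\label{grad}
\|\mathbb P(\eps^{-1}F\eta\,\no)\|\le C\|\eta\|_{H^1}.
\end{equation}
Indeed, $\Phi=\int_0^\rho\hat F_\eps\,d\rho'$ belongs to $\A$, and $\nabla(\eta\Phi)=\eps^{-1}F\eta\,\no+O(|\eta|+|\nabla\eta|)$.

\subsection{Potentials of Thin Layers}

\begin{lem}\label{pot}
Let $F$ be supported in $\{|r|\le3\delta\}$ with mean zero on each level surface of $r$. Write $F_r=F(r,\cdot)$ and let $\Delta\pi=F$ on $\T^d$. Then there is a function $\kappa_0$ on $\G_t^\eps$ such that for $|r|\le3\delta$
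\begin{gather}
\|\nabla\pi\|+\|\nabla\pi(r,\cdot)\|+\|\kappa_0\|_{H^1}\le C_*\int\|F_{r'}\|\,dr',\label{pot1}\\
\Big\|\p_\no\pi(r,\cdot)-\frac12\int\operatorname{sgn}(r-r')F_{r'}\,dr'-\kappa_0\Big\|\le C_*\int|r-r'|\,\|F_{r'}\|_{H^1}\,dr'.\label{pot2}
\end{gather}
\end{lem}

\begin{proof}
Up to a constant, $\pi=\int\pi_{r'}\,dr'$, where $\pi_{r'}$ is the single layer potential with density $F_{r'}$ on the surface $\{r=r'\}$. We use the following classical facts, cf.\ \cite[Chapter 7]{Ta}. They hold uniformly, because these surfaces lie in a fixed compact family of smooth hypersurfaces up to a perturbation that is $O(\eps)$ in every $C^k$.

First, $\|\nabla\pi_{r'}\|\le C_*\|F_{r'}\|$. Second, $\|\nabla^{j+1}\pi_{r'}(r,\cdot)\|\le C_*\|F_{r'}\|_{H^j}$ for $j=0,1$ and $r\ne r'$. Third, the one-sided limits of $\p_\no\pi_{r'}$ at $r=r'$ are $\pm\frac12F_{r'}+\kappa_{r'}$, where $\kappa_{r'}$ arises from $F_{r'}$ by a pseudodifferential operator of order $-1$.

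Put $\kappa_0=\int\kappa_{r'}\,dr'$. Then \eqref{pot1} is immediate, and \eqref{pot2} follows by integrating $\p_\no^2\pi_{r'}$ from $r'$ to $r$.
\end{proof}

\subsection{Spectral Estimate}

The operator $\mathcal L_0=-\p_\rho^2+f''(\theta_0)$ on $L^2(\R)$ has the quadratic form $\int(\theta_0')^2|(\varphi/\theta_0')'|^2d\rho$ and the essential spectrum $[\alpha^2,\infty)$. Hence $0$ is a simple isolated eigenvalue with eigenfunction $\theta_0'$. We define a nonnegative symmetric operator on $\T^d$ by
\begin{equation}\label{K0}
\langle\K_0z,z\rangle=\int\eps g_0^2\big|\nabla(z/g_0)\big|^2+\frac{\alpha^2}{\eps}\big(1-\vartheta'(r)^2\big)z^2\,dx .
\end{equation}
Since $\theta_0'''=f''(\theta_0)\theta_0'$ and $\theta_0''/\theta_0'$ is bounded, we have
\begin{equation}\label{K1}
\K_0=-\eps\Delta+\eps^{-1}f''(\theta_0(\rho))+O(1),\qquad \K_0(\eta g_0)=-\eps g_0\Delta\eta\quad\text{for }|r|<\delta,
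\end{equation}
where $O(1)$ is a bounded potential. Let
\[
(\Pi\varphi)(s)=\int_{-\delta}^{\delta}\theta_0'(r/\eps)\varphi(r,s)\,dr,\qquad\text{so that}\quad\|\Pi\varphi\|\le C_*\sqrt\eps\,\|\varphi\| .
\]

\begin{lem}[Spectral Estimate]\label{spec}
Let $z=\eta g_0+\psi$ with $\Pi\psi=0$. Then
\begin{align}
\|\eta\|_{H^1}^2+\eps\|\nabla\psi\|^2+\eps^{-1}\|\psi\|^2&\le C_*\big(\langle\K_0z,z\rangle+\eps\|z\|^2\big),\label{sp1}\\
\sqrt\eps\,\|\eta\|_{H^2}+\eps\|\nabla^2\psi\|+\|\nabla\psi\|+\eps^{-1}\|\psi\|&\le C_*\big(\|\K_0z\|+\|\eta\|_{H^1}\big).\label{sp2}
\end{align}
\end{lem}

\begin{proof}
Choose smooth $\chi_1(r),\chi_2(r)$ with $\chi_1^2+\chi_2^2=1$, $\chi_1=1$ for $|r|\le\delta/2$ and $\chi_1=0$ for $|r|\ge\delta$. Then $\langle\K_0\psi,\psi\rangle\ge\sum_i\langle\K_0\chi_i\psi,\chi_i\psi\rangle-C\eps\|\psi\|^2$. On the support of $\chi_2$ the potential in \eqref{K1} exceeds $\alpha^2/(2\eps)$. For $\chi_1\psi$ we drop the tangential derivatives in \eqref{K0}, bound the Jacobian from below, and use the spectral gap of $\mathcal L_0$ on each normal line. Here $\Pi(\chi_1\psi)=\Pi((\chi_1-1)\psi)$ is exponentially small. This gives $\langle\K_0\psi,\psi\rangle\ge c_*\eps^{-1}\|\psi\|^2$. With \eqref{K1} it follows that
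\begin{equation}\label{sp3}
\langle\K_0\psi,\psi\rangle\ge c_*\big(\eps\|\nabla\psi\|^2+\eps^{-1}\|\psi\|^2\big),\qquad
\|\K_0\psi\|\ge c_*\big(\eps\|\nabla^2\psi\|+\|\nabla\psi\|+\eps^{-1}\|\psi\|\big).
\end{equation}

For a function $\varphi$ on $\G^\eps_t$ we have $\langle\K_0\psi,\varphi g_0\rangle=\int\theta_0'\,\nabla_\tau\psi\cdot\nabla_\tau\varphi\,dx$. This integral vanishes if the metric and the Jacobian are frozen at $r=0$, because $\Pi\psi=0$. The error carries a factor $r\theta_0'$. Estimating it directly, or after an integration by parts in $s$, we get
\begin{equation}\label{sp4}
|\langle\K_0\psi,\varphi g_0\rangle|\le C\eps^{3/2}\min\big(\|\psi\|_{H^1}\|\varphi\|_{H^1},\ \|\psi\|_{H^2}\|\varphi\|\big).
\end{equation}

From $\Pi z=(\sigma+o(1))\eta$ we obtain $\|\eta\|^2\le C_*\eps\|z\|^2$. Also $\langle\K_0(\eta g_0),\eta g_0\rangle\ge c_*\|\nabla_\G\eta\|^2$. Thus \eqref{sp1} follows from \eqref{sp3} and from \eqref{sp4} with $\varphi=\eta$. Finally, by \eqref{K1},
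\[
\K_0z=-\theta_0'\Delta_\G\eta+\K_0\psi+O(\eps^{3/2}\|\eta\|_{H^2})\quad\text{in }L^2 .
\]
By \eqref{sp4} with $\varphi=\eps\Delta_\G\eta$, the product of the first two terms is at most $C\eps\cdot\sqrt\eps\|\eta\|_{H^2}\cdot\eps\|\psi\|_{H^2}$. Together with \eqref{sp3} and elliptic regularity on $\G_t^\eps$, this proves \eqref{sp2}.
\end{proof}

\section{Matched Asymptotics}\label{S3}

With $\mu=-\eps\Delta c+\eps^{-1}f'(c)$ and a modified pressure, \eqref{NS}-\eqref{AC} read
\begin{equation}\label{sys}
\p_t\ve+\ve\cdot\nabla\ve-\nu\eps^2\Delta\ve+\nabla p=\mu\nabla c,\qquad\Div\ve=0,\qquad\p_tc+\ve\cdot\nabla c=-m\mu .
\end{equation}
We treat $\nu\in[0,K]$ as an independent parameter. All bounds in this section are uniform in $\nu$.

\subsection{The Layer System}

The linearization of the first equation in \eqref{layer} at $(\U,W)$ acts on a tangent field $\Y$ and scalars $Z,Q$ by
\[
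\mathsf N(\Y,Z,Q)=\mathbf P_\G\big((\p_t+\U\cdot\nabla)\Y+\Y\cdot\nabla_\G\U\big)+W\p_\rho\Y+Z\p_\rho\U+\nabla_\G Q-\nu\p_\rho^2\Y .
\]

\begin{prop}\label{lay}
Let $m>0$ and let $\U^0$ be confined.

\emph{1.} There is $T>0$ such that \eqref{layer} has a confined solution on $[0,T]$ with initial value $\U^0$.

\emph{2.} Let $(\U,W,P)$ be a confined solution on $[0,T]$, and let $\mathbf F,F_1,F_2\in\RR$ with $\mathbf F$ tangential. Then
\begin{equation}\label{linlay}
\mathsf N(\Y,Z,Q)=\mathbf F,\qquad\Div_\G\Y+\p_\rho Z=F_1,\qquad m\p_\rho Q+(\theta_0')^2Z=F_2
\end{equation}
has a smooth solution on $[0,T]$ with $\Y,\p_\rho Z,Q\in\RR$.
\end{prop}

\begin{proof}
\textbf{Step 1: Reduction.} We bring both problems into the form
\begin{equation}\label{red}
\begin{gathered}
\mathsf N(\Y,Z,Q)+\iota\big(\mathbf P_\G(\Y\cdot\nabla_\G\Y)+Z\p_\rho\Y\big)=\mathbf F,\\
\p_\rho Z=-\Div_\G\Y,\qquad\int_\R(\theta_0')^2Z\,d\rho=0,\qquad mQ=\int_\rho^{\pm\infty}(\theta_0')^2Z\,d\rho'
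\end{gathered}
\end{equation}
with $\iota\in\{0,1\}$. The second line determines $Z$ and $Q$ from $\Y$.

In part 2 we subtract a solution $(0,Z^0,Q^0)$ of the last two equations of \eqref{linlay}. The constant of integration in $Z^0$ is chosen such that $Q^0\in\RR$. This gives \eqref{red} with $\iota=0$ and $\mathbf F\in\RR$, and we prescribe $\Y(0)=0$.

In part 1 we linearize at the background $\sum_\pm\Theta^\pm\ve_0^\pm|_\G$, with $W$ and $P$ determined by the second line of \eqref{layer}. This gives \eqref{red} with $\iota=1$. By the trace of \eqref{E1} on $\G$, all derivatives of $\mathbf F$ are $O(\jr e^{-2\alpha|\rho|})$.

In both cases the background satisfies $|\p_\rho\U|\le C\theta_0'$ and $|W|\le K_0\jr$.

\textbf{Step 2: Sobolev estimates.} Let $X=\jr\p_\rho$, let $\nabla$ be the covariant derivative on $\G_t$, and put $\|\Y\|_k^2=\sum_{i+j\le k}\|X^i\nabla^j\Y\|^2$, with norms in $L^2(\R\times\G_t)$. The functions $\U$ and $W/\jr$ are bounded together with all such derivatives. Hardy's inequality and $XZ=-\jr\Div_\G\Y$ give
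\begin{equation}\label{hardy}
\|Z/\jr\|_{k-1}+\|X(Z/\jr)\|_{k-1}\le C\|\Y\|_k .
\end{equation}
So the only derivative of $Z$ of order at most $k$ that is not controlled is $\nabla^kZ$. We put $\mathcal D=\|\theta_0'\nabla^kZ\|$.

Let $k\ge8$ and $i+j\le k$. We apply $X^i\nabla^j$ to \eqref{red} and test with $X^i\nabla^j\Y$. Consider first the pressure. The formula for $Q$ gives $\|\nabla^jQ\|\le C\|\theta_0'\nabla^jZ\|$. For $i=0$ we integrate by parts on $\G_t$ and then in $\rho$. Up to commutator terms bounded by $C(\mathcal D+\|\Y\|_k)\|\Y\|_k$,
\[
\langle\nabla^j\nabla_\G Q,\nabla^j\Y\rangle=\langle\nabla^jQ,\p_\rho\nabla^jZ\rangle=\frac1m\|\theta_0'\nabla^jZ\|^2 .
\]
For $j=k$ this is the good term $\mathcal D^2/m$. For $i\ge1$, the relation $mXQ=-\jr(\theta_0')^2Z$ and \eqref{hardy} show that $\|X^i\nabla^{j+1}Q\|\le C(\mathcal D+\|\Y\|_k)$.

The commutator $[X^i,\p_\rho^2]$ is a combination of the operators $\p_\rho X^l$, $l\le i$, with bounded coefficients. Its contribution is absorbed by the viscous dissipation, up to $C\nu\|\Y\|_k^2$.

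In the remaining terms we write $(W+\iota Z)\p_\rho=\jr^{-1}(W+\iota Z)X$. The transport terms of top order are integrated by parts. The term $\nabla^kZ\,(\p_\rho\U+\iota\p_\rho\Y)$ has norm at most $C(1+\iota\|\p_\rho\Y/\theta_0'\|_\infty)\mathcal D$. Every other term has norm at most $C(1+\iota\|\Y\|_{k-1})\|\Y\|_k$. To see this, use \eqref{hardy} and estimate the factor with fewer derivatives in $L^\infty$, noting that $k/2+3\le k-1$. Young's inequality now gives
\begin{equation}\label{hk}
\frac d{dt}\|\Y\|_k^2\le C_k\big(1+\iota\|\Y\|_{k-1}+\iota\|\p_\rho\Y/\theta_0'\|_\infty^2\big)\big(1+\|\Y\|_k^2\big).
\end{equation}

\textbf{Step 3: Decay.} Choose $\gamma_0\in(0,2\alpha)$ smaller than the decay rates of $\mathbf F$, $\Y(0)$ and the background shear $\p_\rho\U$. In part 1 we can take $\gamma_0>\alpha$. Put $\gamma(t)=\gamma_0e^{-K_0t}$ and $|\Y|_\gamma=\|e^{\gamma(t)\jr}\Y\|$, and test \eqref{red} with $e^{2\gamma\jr}\Y$. The term $W\p_\rho\Y$ produces the factor $\gamma|W|\le\gamma K_0\jr$, which is compensated by $\gamma'\jr$. Moreover, $|\nabla_\G Q|\le C\jr e^{-2\alpha|\rho|}\|\nabla Z/\jr\|_{L^2(\R)}$. Hence
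\begin{equation}\label{wt}
\frac d{dt}|\Y|_\gamma^2\le C\big(1+\iota\|Z\|_\infty+\iota\|\Y\|_3\big)|\Y|_\gamma^2+C\big(1+\|\Y\|_2^2\big).
\end{equation}
Interpolation on the sets $[\rho,\rho+1]\times\G_t$ shows that derivatives of order $j\le k-2$ in $(\rho,s)$ satisfy
\begin{equation}\label{interp}
|\p^j\Y|\le C_k\big(|\Y|_\gamma+\|\Y\|_k\big)\,e^{-\gamma(t)(1-\frac{j+2}k)|\rho|}.
\end{equation}

\textbf{Step 4: Conclusion.} For $\iota=0$, \eqref{hk} and \eqref{wt} bound all norms on $[0,T]$. For $\iota=1$ we take $T$ small and $k_0\ge8$ large such that $\gamma(T)(1-3/k_0)>\alpha$. By \eqref{interp}, $y=|\Y|_\gamma^2+\|\Y\|_{k_0}^2$ then controls $\|\p_\rho\Y/\theta_0'\|_\infty^2$ and $\|Z\|_\infty^2$. Thus $y'\le C(1+y)^2$, and $y$ is bounded after decreasing $T$. Induction in \eqref{hk} bounds all higher norms on the same interval. By \eqref{interp}, all derivatives in $(\rho,s)$ decay at every rate below $\gamma(T)$. The equation gives the same for time derivatives.

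To construct solutions, replace $\nu$ by $\nu+\varsigma$, add $\varsigma\nabla^*\nabla\Y$, and multiply $(W+\iota Z)\p_\rho\Y$ by a cutoff $\chi(\varsigma\rho)$. The map $\Y\mapsto\nabla_\G Q$ is given by a bounded nonnegative form on $H^1$. So the new problems are semilinear parabolic and have smooth local solutions. The estimates above hold for them uniformly in $\varsigma$, and we let $\varsigma\to0$.
\end{proof}

\subsection{The Outer and Inner Expansions}

All unknowns in this subsection and the next are formal power series in $\eps$. The interface $\G^\eps$ is the normal graph of $h=\sum_{k\ge1}\eps^kh_k$, and functions on $\G^\eps$ are identified with functions on $\G$. To avoid a compatibility condition, we allow the divergence to be a series $\lambda$ that depends only on $t$.

The outer unknowns $\ve^\pm,p^\pm$ have coefficients $\ve_k^\pm,p_k^\pm\in C^\infty(\overline{\Omega^\pm})$. They are evaluated near $\G$ by Taylor expansion. We require
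\begin{alignat}{2}
\p_t\ve^\pm+\ve^\pm\cdot\nabla\ve^\pm-\nu\eps^2\Delta\ve^\pm+\nabla p^\pm=0,\qquad\Div\ve^\pm&=\lambda&\qquad&\text{in }\Omega^\pm,\label{out}\\
\ve^\pm\cdot\no&=V+\eps j^\pm&&\text{on }\G^\eps,\label{kin}
\end{alignat}
where the fluxes $j^\pm(s,t)$ are further unknowns.

Near the interface we put $x=s+\eps\rho\,\no$ and $\ve=\U+\eps W\no$, $p=P$, $c=\theta_0+\eps\hat c$, where
\begin{equation}\label{ans}
\begin{gathered}
\U=V\no+\mathbf P_{\G^\eps}\Big(\sum_\pm\Theta^\pm\ve^\pm(x)+\Y\Big),\qquad P=\sum_\pm\Theta^\pm p^\pm(x)+Q,\\
W=\sum_\pm\Theta^\pm\Big(j^\pm+\no\cdot\frac{\ve^\pm(x)-\ve^\pm(s)}\eps\Big)+Z .
\end{gathered}
\end{equation}
The coefficients of $\Y,Z,Q,\hat c$ belong to $\RR$, and those of $\Y$ are tangent to $\G$. A prime denotes differentiation in $(x,t)$ at fixed $\rho$. Primed operators are tangential, with coefficients that are smooth in $r=\eps\rho$. We have
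\[
D_t=\p_t'+\ve\cdot\nabla'+W\p_\rho,\qquad\eps^2\Delta=\p_\rho^2+\eps(\Delta r)\p_\rho+\eps^2\Delta' .
\]
With $M=-D_tc/m$ and $\mathbf J=D_t\ve-\nu\eps^2\Delta\ve$, system \eqref{sys} becomes
\begin{align}
\mathbf P_{\G^\eps}\mathbf J+\nabla'P-\eps M\nabla'\hat c=0,\qquad\p_\rho W+\Div'\ve-\lambda&=0,\label{in1}\\
\p_\rho P-M\p_\rho c+\eps\,\no\cdot\mathbf J&=0,\label{in2}\\
M+\eps^{-1}\big(\p_\rho^2c-f'(c)\big)+(\Delta r)\p_\rho c+\eps^2\Delta'\hat c&=0.\label{in3}
\end{align}

\subsection{Existence of Expansion Terms}

\begin{lem}\label{formal}
System \eqref{out}-\eqref{in3} has a formal solution whose terms of order zero are $(\ve_0^\pm,p_0^\pm)$ and the solution of \eqref{layer} from Proposition~\ref{lay}.
\end{lem}

\begin{proof}
We use three observations.

(a) All equations depend smoothly on the unknowns and on $\eps$, up to $\eps=0$. Hence the terms of order $k\ge1$ solve the linearization of the equations for $\eps=0$, with sources that depend only on terms of lower order.

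(b) Suppose that \eqref{out}-\eqref{kin} hold up to order $k$. Then the left-hand sides of \eqref{in1} have coefficients in $\RR$ up to order $k$, and that of \eqref{in2} up to order $k+1$. Indeed, for $\pm\rho\ge1$ and modulo $\RR$, they are the Taylor expansions of the residuals of \eqref{out}, with the normal component multiplied by $\eps$. These residuals are taken for the field $\ve^\pm+(V+\eps j^\pm-\ve^\pm(s)\cdot\no)\no=\ve^\pm+O(\eps^{k+1})$. All coefficients in \eqref{in3} belong to $\RR$ in any case.

(c) If $F\in\RR$ and $\int F\theta_0'\,d\rho=0$, then $\mathcal L_0\hat c=F$ has the solution $\hat c=-\theta_0'\int_0^\rho(\theta_0')^{-2}\int_{-\infty}^{\rho'}F\theta_0'$, which lies in $\RR$.

For $\eps=0$ we have $M=-\theta_0'W/m$. With $\lambda_0=0$, equations \eqref{in1}-\eqref{in2} are the layer system. Its solution has the form \eqref{ans}, because $\p_\rho W$ tends to $-\Div_\G\ve_0^\pm=\no\cdot\p_\no\ve_0^\pm$. Equation \eqref{in3} reads $\mathcal L_0\hat c=M-H_\G\theta_0'$. It is solvable since $\int M\theta_0'=\int\p_\rho P=\jump{p_0}=\sigma H_\G$.

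Let $k\ge1$, and let all terms of lower order be known. Add $\theta_0'$ times \eqref{in3} to \eqref{in2} and integrate over $\rho$. By (b), this makes sense at order $k$. For $\eps=0$ and arbitrary values of the unknowns, the result is $(p^+-p^-)|_{\G^\eps}-\sigma H_{\G^\eps}$. So by (a), the integrated equation of order $k$ is
\begin{equation}\label{dyn}
\jump{p_k}=\sigma\Delta_\G h_k+bh_k+a,
\end{equation}
with known smooth functions $a,b$. Together with \eqref{out}-\eqref{kin} at order $k$, this is the system of Theorem~\ref{linE}. We obtain $\ve_k^\pm,p_k^\pm,h_k,\lambda_k$.

Next, by (a) and (b), equations \eqref{in1}-\eqref{in2} at order $k$ have the form \eqref{linlay} for $(\Y_k,Z_k+\sum_\pm\Theta^\pm j_k^\pm,Q_k)$, with sources in $\RR$. The source $\mathbf F$ is tangent to $\G$, being the first nonvanishing coefficient of a field tangent to $\G^\eps$. Proposition~\ref{lay} yields $\Y_k,Z_k,j_k^\pm,Q_k$. Since \eqref{in2} and \eqref{dyn} now hold, the solvability condition for \eqref{in3} is satisfied, and (c) gives $\hat c_k$.
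\end{proof}

\subsection{Summary of the Construction}

From now on $\U$ is again the solution of \eqref{layer}. We transfer it to $\G^\eps$ by $\U_\eps=V\no+\mathbf P_{\G^\eps}\U$.

\begin{thm}\label{approx}
There are $\G^\eps$ as in Section~\ref{coord} and smooth $\ve_A,p_A,c_A$ on $\T^d\times[0,T]$ that solve \eqref{sys} up to errors $O(\eps^\infty)$ in every $C^k$, with $\Div\ve_A=0$. They satisfy \eqref{form} and, with $\mu_A=-\eps\Delta c_A+\eps^{-1}f'(c_A)$,
\begin{equation}\label{struct}
\ve_A,p_A\in\A,\qquad c_A\in\theta_0(\rho)+\eps\A_0,\qquad\mu_A\in\A_0,\qquad \ve_A\in\U_\eps+\eps\A+r\A\ \text{ for }|r|\le3\delta .
\end{equation}
\end{thm}

\begin{proof}
Extend $\ve_k^\pm,p_k^\pm$ smoothly to $\T^d$. By Borel's lemma, applied in the spaces of smooth and of rapidly decreasing functions, the series of Lemma~\ref{formal} are Taylor series of smooth functions of $\eps$. We denote these by the same letters and set
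\[
\tilde\ve=\sum_\pm\Theta^\pm\ve^\pm+\zeta(\mathbf P_{\G^\eps}\Y+\eps Z\no),\qquad p_A=\sum_\pm\Theta^\pm p^\pm+\zeta Q,\qquad c_A=\theta_0(\rho)+\eps\zeta\hat c .
\]
For $|r|\ge\sqrt\eps$ the decaying parts are $O(\eps^\infty)$, and so are the residuals by \eqref{out}. For $|r|\le\sqrt\eps$ these functions agree with \eqref{ans} up to $O(\eps^\infty)$, because of \eqref{kin}. There, Taylor's formula in $\eps$ bounds the residuals of \eqref{in1}-\eqref{in3} by $C_k\eps^k\jr^{k+k_1}$ for every $k$, with $k_1$ fixed. Since $|\rho|\le\eps^{-1/2}$, this is $O(\eps^\infty)$. The same argument applies to derivatives.

In particular $\Div\tilde\ve=\lambda(t)+O(\eps^\infty)$. Integration over $\T^d$ gives $\lambda=O(\eps^\infty)$. Hence $\ve_A:=\mathbb P\tilde\ve$ differs from $\tilde\ve$ by $O(\eps^\infty)$ in every $C^k$. The properties \eqref{form} and \eqref{struct} can be read off from the definitions.
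\end{proof}

\section{Stability of the Approximate Solutions}\label{S4}

Let $D_t=\p_t+\ve_A\cdot\nabla$ and $\mathcal L=-\eps\Delta+\eps^{-1}f''(c_A)$. The linearization of \eqref{sys} is
\begin{equation}\label{lin}
\begin{aligned}
\mathsf M(\we,q,u,\mu)&:=D_t\we+\we\cdot\nabla\ve_A-\nu_\eps\Delta\we+\nabla q-\mu\nabla c_A-\mu_A\nabla u=\mathbf F,\\
\mathsf T(\we,u,\mu)&:=D_tu+\we\cdot\nabla c_A+m\mu=G,\qquad\Div\we=0,\qquad\mu=\mathcal Lu .
\end{aligned}
\end{equation}

\subsection{The Good Unknowns and the Energy}

We define
\[
g=\p_\no c_A,\qquad\ba=\zeta\,\frac{\p_\rho\U_\eps}{\theta_0'},\qquad\mathbf A=\nabla\ve_A-\ba\otimes\nabla c_A,
\]
where $\nabla\ve_A$ is the Jacobian. Let $S$ be an upper bound for $S(\U)$ on $[0,T]$. Since $\U$ is confined, \eqref{struct} gives
\begin{equation}\label{coef}
g-g_0\in\A_0,\quad\nabla_\tau c_A\in\eps\A_0,\quad\ba\in\A_0,\quad\ba\cdot\no=0,\quad|\ba|\le S\jr^{-2},\quad\mathbf A\in\A .
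\end{equation}
It also gives $D_t\rho\in\A+\rho\A$, so that $D_t\A\subset\A$.

Let $\bar\U$ be the mean of the two limits of $\U_\eps$ as $\rho\to\pm\infty$. We put
\[
\mathbf B=\zeta\bar\U+(1-\zeta)\ve_0^\pm,\qquad\pt=\p_t+\mathbf B\cdot\nabla,\qquad S_\delta=S+\delta\max_\pm\|\nabla\ve_0^\pm\|_\infty .
\]
The field $\mathbf B$ is uniformly smooth, and $\pt r=0$ for $|r|\le2\delta$. Hence $\pt\rho=0$ and $\pt\vartheta'(r)=0$ everywhere. By \eqref{form},
\begin{equation}\label{vB}
\|\ve_A-\mathbf B\|_\infty\le C_*S_\delta+C\eps .
\end{equation}

To a pair $(\we,u)$ we associate
\begin{gather*}
\eta=\frac{\Pi u}{\Pi g},\qquad\psi=u-\eta g,\qquad z=\eta g_0+\psi,\\
\nabla\pi=(I-\mathbb P)(\ba u),\qquad\hw=\we-\ba u+\nabla\pi .
\end{gather*}
Here $\Pi g=\sigma+O(\eps)$, $\Pi\psi=0$ and $\Div\hw=0$. With a constant $\Lambda\ge1$ we set
\[
\K=\K_0+\Lambda\eps,\qquad E^2=\|\hw\|^2+\langle\K z,z\rangle,\qquad D=\|\K z\| .
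\]
Lemma~\ref{spec} and \eqref{coef} yield
\begin{align}
\|\eta\|_{H^1}+\sqrt\eps\big(\|\nabla\psi\|+\|u\|+\|\nabla_\tau u\|\big)&\le C\big(\langle\K_0z,z\rangle+\eps\|z\|^2\big)^{1/2}\le CE,\label{c1}\\
\sqrt\eps\,\|\eta\|_{H^2}+\eps\|\nabla^2\psi\|+\|\nabla\psi\|+\eps^{-1}\|\psi\|+\eps\|\nabla_\tau^2u\|&\le C_*D+CE .\label{c2}
\end{align}
Since $\ba$ is tangential, $\Delta\pi=\Div_\tau(\ba u)$ has mean zero on each level surface of $r$. So \eqref{pot1} and \eqref{resc} give
\begin{equation}\label{c3}
\|\nabla\pi\|+\sup_r\|\nabla\pi(r,\cdot)\|\le C\sqrt\eps\big(\|u\|+\|\nabla_\tau u\|\big)\le CE .
\end{equation}
Using $\|u\|\le C\|z\|$ we obtain, with $C$ independent of $\Lambda$,
\[
\|\nabla\pi\|^2=\langle\ba u,\nabla\pi\rangle\le C\sqrt\eps\,\|z\|\big(\langle\K_0z,z\rangle+\eps\|z\|^2\big)^{1/2}.
\]
We can therefore fix $\Lambda$ such that
\begin{equation}\label{coerc}
\|\nabla\pi\|^2\le\tfrac12E^2 .
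\end{equation}

\begin{thm}\label{stab}
There is $m_*=m_*(f,\G)$ such that for $m>m_*S_\delta$ and small $\eps$, every strong solution of \eqref{lin} satisfies
\[
\sup_{t\in[0,T]}E(t)^2\le C\Big(E(0)^2+\int_0^T\|\mathbf F\|^2+\|G\|^2\,dt\Big).
\]
\end{thm}

\subsection{Equations for the Good Unknowns}

We begin with the chemical potential. We have $\mathcal L\nabla c_A=\nabla\mu_A$, and the symmetric matrix $\nabla\no$ annihilates $\no$. Therefore
\[
\mathcal Lg-\p_\no\mu_A=-\eps\big(\Delta\no\cdot\nabla c_A+2\nabla\no:\nabla_\tau\nabla c_A\big)\in\A_0 .
\]
Moreover, by \eqref{K1},
\begin{gather*}
\mathcal L(\eta g)=\eta\mathcal Lg-\eps g\Delta\eta-2\eps\nabla\eta\cdot\nabla_\tau g,\\
\K(\eta g_0)=-\eps g_0\Delta\eta+\Lambda\theta_0'\eta,\qquad|(\mathcal L-\K)\psi|\le C|\psi| .
\end{gather*}
Since $g-g_0$ and $\nabla_\tau g$ belong to $\A_0$, there is $\beta\in\A_0$ such that
\begin{equation}\label{mu}
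\mu=\eta\,\p_\no\mu_A+\K z+\beta\eta+R_0,\qquad\|R_0\|\le C\big(\|\psi\|+\eps^{3/2}\|\eta\|_{H^2}\big)\le C\eps(D+E).
\end{equation}

Next we apply $\p_\no$ to the equations of the approximate solution. Commuting $\no$ with $D_t$ and $\p_i$ produces the derivatives $D_t\no\cdot\nabla$ and $\p_i\no\cdot\nabla$. They are tangential because $|\no|=1$, so they are bounded on $\A$. The commutator with $\nu_\eps\Delta$ is bounded as well, since $\nu_\eps\le K\eps^2$. Thus, uniformly for $|r|\le3\delta$,
\begin{equation}\label{transl}
\mathsf M(\p_\no\ve_A,\p_\no p_A,g,\p_\no\mu_A)=O(1),\qquad\mathsf T(\p_\no\ve_A,g,\p_\no\mu_A)=O(1),\qquad\mu_Ag=\p_\no p_A+O(1).
\end{equation}
The last relation is the normal component of the momentum equation.

\begin{lem}\label{mom}
For some pressure $\hat q$,
\[
D_t\hw-\nu_\eps\Delta\hw+\nabla\hat q=(\K z-\ba\cdot\nabla\pi)\nabla c_A+\mathbf R_1,\qquad\|\mathbf R_1\|\le C\big(D+E+\|\mathbf F\|+\|G\|\big).
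\]
\end{lem}

\begin{proof}
We have $\we\cdot\nabla\ve_A=\ba(\we\cdot\nabla c_A)+\mathbf A\we$. Hence, for arbitrary arguments,
\begin{equation}\label{id}
\mathsf M-\ba\mathsf T=(D_t+\mathbf A-\nu_\eps\Delta)(\we-\ba u)+\nabla q-\mu(\nabla c_A+m\ba)-\mathsf Xu,
\end{equation}
where
\[
\mathsf Xu=\mu_A\nabla u+\nu_\eps\Delta(\ba u)-u(D_t\ba+\mathbf A\ba).
\]
We first use \eqref{id} for the arguments in \eqref{transl}. Since $\p_\no\ve_A-\ba g=\mathbf A\no\in\A$, we get
\[
\mathsf Xg+\p_\no\mu_A(\nabla c_A+m\ba)=\nabla\p_\no p_A+O(1).
\]
Furthermore, $\mathsf X(\eta g)=\eta\mathsf Xg+\mu_Ag\nabla\eta+O(|\nabla\eta|+\eps|\nabla^2\eta|)$. With the last relation in \eqref{transl} we conclude that
\[
\mathsf X(\eta g)+\eta\,\p_\no\mu_A(\nabla c_A+m\ba)=\nabla(\eta\,\p_\no p_A)+O\big(|\eta|+|\nabla\eta|+\eps|\nabla^2\eta|\big).
\]

Now we use \eqref{id} for the solution of \eqref{lin}, and insert $u=\eta g+\psi$ and \eqref{mu}. By \eqref{c2}, the terms $\mathsf X\psi$, $R_0\nabla c_A$ and $m\ba(\K z+\beta\eta+R_0)$ have norm at most $C(D+E)$. By \eqref{grad}, $\beta\eta\nabla c_A$ is a gradient up to a term of norm $CE$. So, up to gradients and admissible remainders,
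\[
(D_t+\mathbf A-\nu_\eps\Delta)(\hw-\nabla\pi)=\K z\,\nabla c_A .
\]
Finally, $D_t\nabla\pi=\nabla D_t\pi-(\ba\cdot\nabla\pi)\nabla c_A-\mathbf A^\top\nabla\pi$, and the terms containing $\mathbf A$ have norm at most $CE$.
\end{proof}

In the equation for $u$, the shear contributes a term whose norm is of order $\eps^{-1/2}E$. The dissipation is too weak to absorb it. The next lemma shows that $\nabla\pi$ cancels it.

\begin{lem}\label{ord}
There is a function $\kappa$ on $\G^\eps_t$ with $\|\kappa\|_{H^1}\le CE$ such that
\begin{equation}\label{zeq}
\pt z+m\K z+\hw\cdot\nabla c_A=\kappa g_0+R_2,\qquad\|R_2\|\le(C_*S_\delta+o(1))D+C(E+\|G\|).
\end{equation}
Moreover, $\|\pt(u-z)\|\le C(\eps D+E+\|G\|)$.
\end{lem}

\begin{proof}
We write $\simeq$ for equality up to terms that satisfy the bound for $R_2$. Inserting $u=\eta g+\psi$, $\we=\hw+\ba u-\nabla\pi$ and \eqref{mu} into $\mathsf T=G$ gives
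\begin{equation}\label{o1}
gD_t\eta+\eta(D_tg+m\p_\no\mu_A)+D_t\psi+m\K z+\hw\cdot\nabla c_A-g_0\p_\no\pi\simeq0 .
\end{equation}
Here we used $\ba\cdot\nabla c_A=O(\eps)$, $\nabla c_A-g_0\no=O(1)$ and \eqref{c3}.

\textbf{Step 1: The transport terms.} By \eqref{vB} and \eqref{c2}, $D_t\psi\simeq\pt\psi$. By \eqref{struct},
\[
gD_t\eta\simeq g\pt\eta+g_0(\U_\eps-\bar\U)\cdot\nabla_\G\eta .
\]
Since $\Div\ve_A=0$, we have $\no\cdot\p_\no\ve_A=-\Div_\G\U_\eps+O(\eps+|r|)$. So the second relation in \eqref{transl} and \eqref{coef} imply $D_tg+m\p_\no\mu_A=g_0\Div_\G\U_\eps+O(1)$. Altogether,
\begin{equation}\label{o2}
gD_t\eta+\eta(D_tg+m\p_\no\mu_A)\simeq g\pt\eta+g_0\Div_\G\big(\eta(\U_\eps-\bar\U)\big)+g_0\eta\Div_\G\bar\U .
\end{equation}

\textbf{Step 2: The potential.} We apply Lemma~\ref{pot} to
\[
F=\Div_\tau(\ba u)=\eps^{-1}\Div_\G(\eta\,\p_\rho\U_\eps)+F^1 .
\]
The remainder $F^1$ is the sum of $\Div_\tau(\ba\psi)$ and of terms in $\A_0\eta+\A_0\cdot\nabla\eta$. The bound $|\ba|\le S\jr^{-2}$, the Cauchy-Schwarz inequality in $r$ and \eqref{c1}-\eqref{c2} give
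\begin{align*}
\int\|F^1_r\|\,dr&\le\sqrt\eps\big(C_*S\|\nabla\psi\|+C\|\psi\|\big)+C\eps\|\eta\|_{H^1}\le\sqrt\eps\,(C_*SD+CE),\\
\eps\int\jr\|F_r\|_{H^1}\,dr&\le\eps^{3/2}\big(C_*S\|\nabla_\tau^2u\|+C\|\nabla_\tau u\|+C\|u\|\big)\le\sqrt\eps\,(C_*SD+CE).
\end{align*}
Furthermore, $|r-r'|\le C_*\eps\jr\langle\rho'\rangle$ and $\frac12\int\operatorname{sgn}(\rho-\rho')\p_\rho\U_\eps(\rho')\,d\rho'=\U_\eps-\bar\U$. Hence \eqref{pot2} shows that
\[
\big\|\big(\p_\no\pi-\Div_\G(\eta(\U_\eps-\bar\U))-\kappa_0\big)(r,\cdot)\big\|\le\sqrt\eps\,\jr(C_*SD+CE),
\]
where $\|\kappa_0\|_{H^1}\le CE$. As $\int\jr^2g_0^2\,dr\le C_*/\eps$, we obtain
\begin{equation}\label{o3}
g_0\p_\no\pi\simeq g_0\Div_\G\big(\eta(\U_\eps-\bar\U)\big)+\kappa_0g_0 .
\end{equation}
The shear terms in \eqref{o2} and \eqref{o3} cancel in \eqref{o1}. With $\kappa=\kappa_0-\eta\Div_\G\bar\U$ we arrive at
\begin{equation}\label{o4}
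g\pt\eta+\pt\psi+m\K z+\hw\cdot\nabla c_A\simeq\kappa g_0 .
\end{equation}

\textbf{Step 3: The time derivative of $\eta$.} Parametrize $\G_t^\eps$ over a fixed manifold. In the coordinates $(r,s)$ with $|r|\le2\delta$, the operator $\pt$ is $\p_t$ plus a bounded tangential derivative. Since $\Pi\psi=0$, it follows that $\|\Pi\pt\psi\|\le C\sqrt\eps\|\nabla\psi\|\le CE$. Also $\Pi(g\pt\eta)=(\Pi g)\p_t\eta+O(|\nabla_\G\eta|)$. Applying $\Pi$ to \eqref{o4} therefore gives
\[
\|\p_t\eta\|\le C\sqrt\eps\big(\eps^{-1}E+D+\|G\|\big).
\]
By \eqref{resc}, $\|(g-g_0)\pt\eta\|\le C(E+\eps D+\eps\|G\|)$. Because $\pt z=g_0\pt\eta+\pt\psi$, equation \eqref{o4} implies \eqref{zeq}. The last assertion follows from $u-z=\eta(g-g_0)$ and $\pt\A_0\subset\A_0$.
\end{proof}

\subsection{Proof of Theorem~\ref{stab}}

Let $\Phi=(E+\|\mathbf F\|+\|G\|)(E+D)$. Testing the equation of Lemma~\ref{mom} with $\hw$ gives
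\begin{equation}\label{en1}
\frac12\frac d{dt}\|\hw\|^2\le\langle\K z,\hw\cdot\nabla c_A\rangle-\langle\ba\cdot\nabla\pi,\hw\cdot\nabla c_A\rangle+C\Phi .
\end{equation}
In both products we substitute $\hw\cdot\nabla c_A$ from \eqref{zeq}.

The weights in \eqref{K0} are annihilated by $\pt$, and $\pt\nabla=\nabla\pt-(\nabla\mathbf B)^\top\nabla$. So the transport theorem yields
\[
\frac12\frac d{dt}\langle\K z,z\rangle=\langle\K z,\pt z\rangle+O(E^2).
\]
By \eqref{K0}, $\langle\K(\kappa g_0),\kappa g_0\rangle\le C\|\kappa\|_{H^1}^2$. Thus $|\langle\K z,\kappa g_0\rangle|\le CE^2$, and
\begin{equation}\label{en2}
\langle\K z,\hw\cdot\nabla c_A\rangle\le-\frac12\frac d{dt}\langle\K z,z\rangle-\big(m-C_*S_\delta-o(1)\big)D^2+C\Phi .
\end{equation}

For the second product, \eqref{resc} and \eqref{c3} give $\|\ba\cdot\nabla\pi\|\le C\sqrt\eps E$, while $\|\kappa g_0\|\le C\eps^{-1/2}E$. Using both assertions of Lemma~\ref{ord}, we find
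\[
-\langle\ba\cdot\nabla\pi,\hw\cdot\nabla c_A\rangle\le\langle\ba\,\pt u,\nabla\pi\rangle+C\Phi .
\]
We apply the transport theorem to $\frac12\|\nabla\pi\|^2=\int\ba u\cdot\nabla\pi-\frac12|\nabla\pi|^2\,dx$. The term with $\nabla\pt\pi$ drops out, since $\ba u-\nabla\pi$ is divergence free. By \eqref{resc}, \eqref{c1} and \eqref{c3},
\[
\Big|\frac12\frac d{dt}\|\nabla\pi\|^2-\langle\ba\,\pt u,\nabla\pi\rangle\Big|\le C\int(|\ba|+|\pt\ba|)|u||\nabla\pi|+|\nabla\pi|^2\,dx\le CE^2 .
\]
Combining these estimates with \eqref{en1} and \eqref{en2}, we obtain
\[
\frac12\frac d{dt}\big(E^2-\|\nabla\pi\|^2\big)+\big(m-C_*S_\delta-o(1)\big)D^2\le C\Phi .
\]
Let $m_*$ be the constant $C_*$ in this inequality. The theorem follows from Young's inequality, \eqref{coerc} and Gronwall's lemma.\qed

\section{Sharp Interface Limit}\label{S5}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\U$ be given by Proposition~\ref{lay}. The function $\jr^2\p_t\p_\rho\U/\theta_0'$ is bounded, uniformly in $\nu$. Hence $S(\U)\le S(\U^0)+CT$, and we can choose $T$ and $\delta$ so small that $m>m_*S_\delta$. Theorem~\ref{approx} then gives part 1, and Theorem~\ref{stab} applies.

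Let $\mathbb E$ be the space of all $(\we,u)$ with $\Div\we=0$ and
\[
\we\in L^2(0,T;H^2)\cap H^1(0,T;L^2),\qquad u\in L^2(0,T;H^3)\cap H^1(0,T;H^1).
\]
We include $\sup_t(\|\we\|_{H^1}+\|u\|_{H^2})$ in its norm. Let $\mathbb F=L^2(0,T;L^2\times H^1)$. For fixed $\eps$, the linear parabolic problem \eqref{lin} has a unique solution in $\mathbb E$ for all $(\mathbf F,G)\in\mathbb F$ and all initial values in $H^1\times H^2$ with $\Div\we(0)=0$.

By \eq\eqref{c1} and \eqref{c3}, $E$ is equivalent to $\|\we\|+\|u\|_{H^1}$ up to fixed powers of $\eps$. So Theorem~\ref{stab} bounds the solution in $L^\infty(0,T;L^2\times H^1)$. The standard estimates for the heat equation and the Stokes system then give, in this order,
\[
u\in L^2(H^2),\qquad\we\in L^2(H^1),\qquad\we\in L^2(H^2)\cap H^1(L^2),\qquad u\in L^2(H^3)\cap H^1(H^1).
\]
In the second step the convection terms are written in divergence form. Because of \eqref{scaling}, each step costs a power of $\eps$ that depends only on $K$. Hence the solution operator has norm at most $\frac14\eps^{-L}$, for some $L=L(K)$ and small $\eps$.

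The pair $(\ve_A+\we,c_A+u)$ solves \eqref{sys} if and only if $(\we,u)$ solves \eqref{lin} with
\[
\mathbf F=-\we\cdot\nabla\we+(\mathcal Lu)\nabla u+n(u)\nabla(c_A+u)-\mathbf R_A,\qquad G=-\we\cdot\nabla u-m\,n(u)-R_A .
\]
Here $n(u)=\eps^{-1}\big(f'(c_A+u)-f'(c_A)-f''(c_A)u\big)$, and $\mathbf R_A,R_A=O(\eps^\infty)$ are the residuals from Theorem~\ref{approx}. Since $d\le3$, the norm of $\mathbb E$ controls $u$ in $L^\infty(L^\infty)$ and $\we,\nabla u$ in $L^2(L^\infty)$. Therefore, after enlarging $L$, the map $(\we,u)\mapsto(\mathbf F,G)\in\mathbb F$ has Lipschitz constant at most $\eps^{-L}R$ on the ball of radius $R\le1$ in $\mathbb E$.

Let $N\ge3L$ and $R=\eps^{N-L}$. The composition of this map with the solution operator has Lipschitz constant at most $\frac14\eps^{N-3L}\le\frac14$. It maps $0$ to a point of norm at most $\frac14\eps^{-L}\cdot2\eps^N=R/2$. So it has a fixed point in the ball. This gives the strong solution, which is unique by the usual energy argument, and proves \eqref{err}. The remaining assertions follow from \eqref{err} and \eqref{form}.
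\end{proof}

\appendix
\section{Wellposedness of the Linearized Two-Phase Euler System}

Let $(\ve_0^\pm,p_0^\pm,\G)$ be as in Theorem~\ref{main}. On $\G$ we put $D_\pm=\p_t+\ve_0^\pm\cdot\nabla$ and $\tilde D_\pm=D_\pm+\Div_\G\ve_0^\pm$. Then $\int_{\G_t}\tilde D_\pm h=\frac d{dt}\int_{\G_t}h$.

\begin{thm}\label{linE}
For all smooth $\mathbf F^\pm$ on $\overline{\Omega^\pm}$ and all smooth $a^\pm,a,b$ on $\G$, there are smooth $\we^\pm,q^\pm,h$ and $\lambda=\lambda(t)$ such that
\begin{alignat*}{2}
\p_t\we^\pm+\ve_0^\pm\cdot\nabla\we^\pm+\we^\pm\cdot\nabla\ve_0^\pm+\nabla q^\pm=\mathbf F^\pm,\qquad\Div\we^\pm&=\lambda&\quad&\text{in }\Omega^\pm,\\
\we^\pm\cdot\no=\tilde D_\pm h+a^\pm,\qquad\jump q&=\sigma\Delta_\G h+bh+a&&\text{on }\G .
\end{alignat*}
\end{thm}

\begin{proof}
As in \cite{SZ}, we split the velocity into an irrotational and a rotational part.

\textbf{Step 1: Reduction to an equation on $\G$.} The divergence theorem in $\Omega_t^\pm$ gives two conditions, which determine $\lambda$ and $\frac d{dt}\int h$. We subtract a function of $t$ from $h$ and gradients of solutions of Neumann problems from $\we^\pm$. So we may assume $a^\pm=0$ and $\lambda=0$, and look for $h$ with mean zero.

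Let $\phi^\pm$ be harmonic in $\Omega_t^\pm$, with $\p_\no\phi^\pm$ equal to the mean-free part of $\tilde D_\pm h$. For a suitable normalization, $\phi^\pm|_\G=\mp\mathcal N_\pm\tilde D_\pm h$. Here $\mathcal N_\pm$ are the Neumann-to-Dirichlet operators, extended by the identity on constants. They are positive self-adjoint operators in the pseudodifferential class $\Psi^{-1}$, with principal symbol $|\xi|^{-1}$, see \cite[Chapter 7]{Ta}.

We put $\we^\pm=\nabla\phi^\pm+\mathbf u^\pm$ and $q^\pm=\pi^\pm-D_\pm\phi^\pm$. Dropping the signs, we need
\[
(\p_t+\ve_0\cdot\nabla)\mathbf u+\mathbf u\cdot\nabla\ve_0+\nabla\pi=\mathbf F-(\nabla\ve_0-\nabla\ve_0^\top)\nabla\phi,\qquad\Div\mathbf u=0,\quad\mathbf u\cdot\no=0,\quad\mathbf u(0)=0 .
\]
The operator $\p_t+\ve_0\cdot\nabla+\nabla\ve_0^\top$ maps gradients to gradients. Hence $\mathbf u$ can be found as the Helmholtz projection of a field that solves, in Lagrangian coordinates, a linear ordinary differential equation in $H^k$. It follows that $\pi^\pm|_\G$ depends on $h$ through an affine causal map, which is bounded from $(h,\p_th)\in C([0,t];H^{k+1}\times H^{k-1/2})$ to $H^{k+1/2}$. The jump condition becomes
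\begin{equation}\label{sc}
\mathcal Ph:=\sum_\pm D_\pm\mathcal N_\pm\tilde D_\pm h-\sigma\Delta_\G h=bh-\jump\pi+a+\ell(t).
\end{equation}
The function $\ell$ is at our disposal, because it can be subtracted from $q^+$.

\textbf{Step 2: The operator $\mathcal P$.} On a fixed manifold, $\mathcal P=A_2\p_t^2+A_1\p_t-\sigma\Delta_\G+A_0$ with
\[
A_2=\mathcal N_++\mathcal N_-,\qquad A_1\in\Psi^0,\quad A_1+A_1^*\in\Psi^{-1},\qquad A_0\in\Psi^1,\quad A_0-A_0^*\in\Psi^0 .
\]
For large $C_0$, the energy $e=\langle A_2\p_th,\p_th\rangle+\sigma\|\nabla_\G h\|^2+\langle A_0h,h\rangle+C_0\|h\|^2$ is equivalent to $\|\p_th\|_{H^{-1/2}}^2+\|h\|_{H^1}^2$. Testing with $\p_th$ gives $e'\le C(e+\|\mathcal Ph\|_{H^{1/2}}^2)$.

Since $A_2\in2(1-\Delta_\G)^{-1/2}+\Psi^{-2}$, conjugation with $(1-\Delta_\G)^{k/2}$ changes $\mathcal P$ by an operator in $\Psi^{-3}\p_t^2+\Psi^{-1}\p_t+\Psi^0$. After $\p_t^2h$ is eliminated by the equation, this is an admissible right-hand side. So for every real $k$ we have the corresponding estimate of $(h,\p_th)\in H^{k+1}\times H^{k-1/2}$ by $\mathcal Ph\in H^{k+1/2}$. The adjoint of $\mathcal P$ has the same form. By duality, the Cauchy problem for $\mathcal P$ is well-posed in all these spaces.

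\textbf{Step 3: Conclusion.} We choose $\ell$ such that $\frac{d^2}{dt^2}\int_{\G_t}h=0$. Testing \eqref{sc} with $A_2^{-1}1$ and using $\langle1,A_2^{-1}1\rangle>0$, we see that this defines $\ell$ as a bounded affine functional of $h$, $\p_th$ and $\jump\pi$. Picard iteration now solves \eqref{sc} with zero initial values on the whole time interval, for every $k\in\mathbb N$. The solution has mean zero, and it is smooth in $t$ by the equations.
\end{proof}

\end{document}
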